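\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\title{Gibbs Polystability and K-polystability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q20 14J45 32W05}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\ck}{{\mathcal K}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\cm}{{\mathcal M}}
\newcommand{\cp}{{\mathcal P}}
\newcommand{\mm}{{\mathbf m}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\di}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\PSH}{\operatorname{PSH}}

\theoremstyle{plain}
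\newtheorem{thm}{\sc Theorem}
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{prop}[lem]{\sc Proposition}
\newtheorem{cor}[lem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{\sc Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{\sc Remark}

\begin{document}
\maketitle

\section{Introduction}

Let $(X,\Delta)$ be a log Fano manifold. Thus $X$ is a complex projective manifold of dimension $n$, $\Delta$ is an effective $\Q$-divisor, the pair is klt, and $L=-(K_X+\Delta)$ is ample. We determine how the K-polystability of $(X,\Delta)$ is related to the singularities of the Slater determinants of $L$.

A \emph{level} is a positive rational number $k$ such that $kL$ is a line bundle. Let $s_1,\dots,s_N$ be a basis of $H^0(X,kL)$, and let $\cd_k$ be $1/k$ times the zero divisor of $\det(s_i(x_j))$ on $X^N$. For a divisor $\Theta$ on $X$, write $\Theta_N$ for the sum of its pullbacks to $X^N$. A connected reductive subgroup $G\subset\Aut(X,\Delta)$ acts diagonally on $X^N$, and the canonical linearization of $L$ defines a semistable locus $(X^N)_{ss}$. We compare the thresholds
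\begin{align*}
\gamma^G_k&=\sup\{\gamma\ ;\ (X^N,\Delta_N+\gamma\cd_k)\text{ is klt on }(X^N)_{ss}\},\\
\delta^G&=\sup\{\gamma\ ;\ \cm-(\gamma-1)\inf_{g\in G}g^*(I-J)\text{ is bounded below}\}.
\end{align*}
Here $\cm$ is the Mabuchi functional of the pair and $I,J$ are Aubin's functionals, on the space of K\"ahler metrics in $c_1(L)$.

\begin{thm}\label{main}
Let $(X,\Delta)$ be a log Fano manifold and $G\subset\Aut(X,\Delta)$ an algebraic subgroup such that
\begin{enumerate}
\item[(R)] $G$ is connected and reductive, and
\item[(F)] the Futaki character vanishes on $G$.
\end{enumerate}
Then $\lim_{k\to\infty}\gamma^G_k=\delta^G$.
\end{thm}

For $G=\Aut_0(X,\Delta)$ this was conjectured by Andreasson, Berman and Svensson \cite[Conjecture 1.2]{abs}. We recall their terminology, in which this group $G$ is assumed reductive. Omitting the superscript when the group is trivial, one calls $(X,\Delta)$
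\begin{itemize}
\item \emph{Gibbs stable} if $\gamma_k>1$ for all large $k$;
\item \emph{Gibbs polystable} if $\liminf\gamma_k\ge1$ and $\gamma^G_k>1$ for all large $k$;
\item \emph{uniformly Gibbs polystable} if $\liminf\gamma_k\ge1$ and $\liminf\gamma^G_k>1$.
\end{itemize}
According to \cite[Conjecture 1.1]{abs}, each of the last two conditions should be equivalent to K-polystability. The next two statements settle that conjecture: the uniform version is true, and the other is false.

\begin{cor}\label{poly}
A log Fano manifold is K-polystable if and only if it is uniformly Gibbs polystable.
\end{cor}

\begin{thm}\label{example}
Let $X$ be the blow-up of $\PP^2$ at $[0:0:1]$. Let $H$ and $\Gamma_d$ be the preimages of the line $\{w=0\}$ and the curve $\{x_0^d+x_1^d+w^d=0\}$, and put
\[
\Delta=\tfrac59H+\tfrac4{9d}\Gamma_d .
\]
For every sufficiently large $d$, the log Fano manifold $(X,\Delta)$ is Gibbs stable, hence Gibbs polystable. It is not K-polystable and has no K\"ahler--Einstein metric.
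\end{thm}

\begin{rmk}
Berman conjectured that a Fano manifold is Gibbs stable exactly when it has a unique K\"ahler--Einstein metric \cite{b1,b2}, and he proved the logarithmic version for curves \cite{b2}. Theorem \ref{example} shows that the logarithmic version fails for surfaces. We do not have an example with $\Delta=0$. Nor do we treat the convergence of the point processes introduced in \cite{abs}.
\end{rmk}

The closest earlier results are in \cite{abs} and its companion papers, where both conjectures are established for curves. In higher dimension, and for $\Delta=0$, \cite[Theorem 1.4]{abs} bounds $\delta^G$ from below by thresholds taken over a set larger than $(X^N)_{ss}$. For the trivial group, the formula of Theorem \ref{main} was proposed in \cite{b1}, and the inequality $\limsup\gamma_k\le\delta$ comes from work of Fujita--Odaka \cite{fo} and Zhang \cite{z}; see also \cite{b3}. We allow the trivial group because Corollary \ref{poly} requires it, but our concern is with groups of positive dimension. These are needed even for Theorem \ref{example}, where $\Aut(X,\Delta)$ is finite.

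The difficulty in bounding $\gamma^G_k$ from below is that the dimension of $X^N$ tends to infinity. Our two steps resemble those of Varolin's extension theorem for pluri-adjoint sections \cite{v}.

The first step of \cite{v} is an estimate of Ohsawa--Takegoshi type \cite{ot}. One cuts off near a divisor and corrects the error by solving a $\dbar$-equation. The only strict positivity comes from a function $\frac1\mu\log(e^v+\ve^2)$, where $v$ has a logarithmic pole along the divisor, and the resulting constant is independent of the dimension. We make a similar cutoff near the divisor $\cd_k$ and correct it by H\"ormander's theorem. The outcome, Theorem \ref{l2}, says that a bound for the volume of a single sublevel set forces integrability. It is a variant of the sublevel set estimate of Guan and Zhou \cite{gzh}.

The second step of \cite{v} is the induction of P\u aun \cite{p} and Siu \cite{s}. One builds a long chain of plurisubharmonic weights, controls each link by one uniform integral bound, and sums the links with Jensen's inequality. Our chains have one link for each of the $N$ points. Combined with Lindeberg's method of exchanging random variables one at a time, they give the required volume bound. This is a form of the upper bound on mean energy whose relevance was pointed out by Berman; see \cite{b2}.

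For the upper bound on $\gamma^G_k$ we follow the quantization method of \cite{b3,abs}. The additional idea is to spend a small fraction of the points on making the configuration semistable.

\tableofcontents

\section{Algebro-geometric consequences of Theorem \ref{main}}\label{alg}

\subsection{Energy and the group action}\label{notation}

Fix a maximal compact subgroup $K\subset G$ and a smooth $K$-invariant metric on $L$ with positive curvature form $\omega$. We normalize $dd^c$ so that $\frac1k\log|s|^2$ is $\omega$-plurisubharmonic for $s\in H^0(X,kL)$. Put $\lambda=\omega^n/L^n$. The metric also determines a probability measure $dV$ on $X$. Locally $dV$ is a smooth volume form times $e^{-\kappa}$, where $dd^c\kappa=[\Delta]$.

Let $\cp$ be the space of probability measures on $X$ with the weak topology. By a \emph{volume form} we mean a smooth positive element of $\cp$. For $x\in X^N$, let $\hat x\in\cp$ give mass $1/N$ to each $x_i$. Relative entropy is written $\Ent(\cdot|\cdot)$, and $\Ent(\mu)=\Ent(\mu|dV)$. Let $\ch$ be the space of K\"ahler potentials, and $\ce$ the Monge--Amp\`ere energy, normalized by $\ce(c)=c$ for constants $c$. Put
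\[
E(\mu)=\sup_{\vp\in\ch}\Big(\ce(\vp)-\int\vp\,d\mu\Big).
\]
By Yau's theorem every volume form is $\mu=(\omega+dd^c\vp)^n/L^n$ for some $\vp\in\ch$. This $\vp$ attains the supremum, and \cite{bbegz}
\[
E(\mu)=(I-J)(\vp),\qquad \cm(\mu)=\Ent(\mu)-E(\mu).
\]
We write $E^G(\mu)=\inf_{g\in G}E(g_*\mu)$.

For $g\in G$ define $u_g\in\ch$ by $g^*dV=e^{-u_g}dV$, so that $g^*\omega=\omega+dd^cu_g$. Changing variables gives
\begin{equation}\label{action}
E(g_*\mu)=E(\mu)+\int u_g\,d\mu-\ce(u_g),\qquad \cm(g_*\mu)=\cm(\mu)+\ce(u_g).
\end{equation}
The map $g\mapsto\ce(u_g)$ is a homomorphism $G\to\R$, and (F) says that it is zero.

Write $G=K\exp\mathfrak p$ with $\mathfrak p=\ii\,\mathrm{Lie}(K)$, and fix a norm on $\mathfrak p$. The function $u_g$ depends only on the coset $Kg$, and is the Kempf--Ness function. In particular $t\mapsto u_{\exp t\xi}(x)$ is convex for $\xi\in\mathfrak p$, with derivative $\langle\mm(\exp(t\xi)x),\xi\rangle$, where $\mm:X\to\mathfrak p^*$ is the moment map. Put $\mm(\mu)=\int\mm\,d\mu$. By the Kempf--Ness theorem, the following are equivalent for $x\in X^N$:
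\begin{enumerate}
\item[(i)] $x$ is semistable;
\item[(ii)] $g\mapsto\sum_iu_g(x_i)$ is bounded below on $G$;
\item[(iii)] the closure of $Gx$ contains a point $z$ with $\mm(\hat z)=0$.
\end{enumerate}

\subsection{K-polystability}

A log Fano manifold is K-polystable if and only if it has a K\"ahler--Einstein metric \cite{b4,li,lxz}. This holds if and only if $G=\Aut_0(X,\Delta)$ satisfies (R), (F) and $\delta^G>1$ \cite{dr,da}; see also \cite{abs}.

\begin{proof}[Proof of Corollary \ref{poly} from Theorem \ref{main}]
If the pair is K-polystable, then $\delta^G>1$. In particular $\cm$ is bounded below, so $\delta\ge1$. Theorem \ref{main}, for $G$ and for the trivial group, gives uniform Gibbs polystability.

Conversely, assume uniform Gibbs polystability. Theorem \ref{main} for the trivial group gives $\cm\ge-\ve E-C_\ve$ for every $\ve>0$. Apply this to $(\exp t\xi)_*\lambda$ for $t\in\R$. By \eqref{action}, $E$ is $O(|t|)$ along this path and $\cm$ is affine with slope $\ce(u_{\exp\xi})$. The slope must therefore vanish. Thus (F) holds, and Theorem \ref{main} gives $\delta^G>1$.
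\end{proof}

\subsection{A Gibbs stable pair that is not K-polystable}

We now deduce Theorem \ref{example} from Theorem \ref{main}. The pair degenerates to a K-polystable pair on which $\C^*$ acts, and Berman's measure on the limit is not invariant under this action. A similar discrepancy between the Futaki invariant and its finite level versions underlies the example of Ono, Sano and Yotsutani \cite{osy}.

Let $Z\subset X$ be the exceptional curve and $F$ a fiber of the ruling. Then $H\sim Z+F$, $-K_X\sim2Z+3F$ and $L\sim_\Q Z+2F$, which is ample. The levels are the positive integers. A basis of $H^0(X,kL)$ consists of the monomials of degree $2k$ in $x_0,x_1,w$ whose degree $j$ in $w$ is at most $k$. The mean value of $j/k$ over this basis is
\[
\theta_k=\frac{\sum_{j=0}^kj(2k-j+1)}{k\sum_{j=0}^k(2k-j+1)}=\frac{4k+2}{9k+6}.
\]
Thus $\theta_k<4/9$ and $\theta_k\to4/9$.

Let $G=\C^*$ act by $g_t[x_0:x_1:w]=[x_0:x_1:tw]$. The action preserves $\cd_k$. As $t\to\infty$, the divisor $g_t\Delta$ tends to
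\[
\Delta^{d}=\tfrac59H+\tfrac49Z+\tfrac4{9d}(F_1+\dots+F_d),
\]
where the $F_j$ are the fibers over $x_0^d+x_1^d=0$. We assume $d\ge3$. Then $\Aut_0(X,\Delta^d)=G$, while $\Aut(X,\Delta)$ is finite.

\begin{lem}\label{limit}
The pair $(X,\Delta^d)$ is K-polystable.
\end{lem}

\begin{proof}
By \cite[Theorem 1.4]{lwx} it suffices to consider $G$-equivariant special test configurations. The Futaki invariant of a nontrivial one is a positive multiple of $\beta=A-S$ for the associated invariant divisorial valuation \cite{f}. Here $A$ is the log discrepancy and $S$ the expected vanishing order.

Integration over the polygon $\{0\le j\le1,\ 0\le a\le2-j\}$ of $L$ gives
\[
S(H)=\tfrac49,\qquad S(Z)=\tfrac59,\qquad S(F)=\tfrac79 .
\]
Hence $\beta(H)=\beta(Z)=0$, and $\beta(F)\ge\frac29-\frac4{9d}>0$ for every fiber $F$. An invariant valuation is monomial with respect to $F+H$ or $F+Z$ for some fiber $F$. These are cones of toric valuations for a maximal torus of $\Aut(X)$, and $A$ and $S$ are linear on them. So $\beta\ge0$, with equality only for $H$ and $Z$, which give product configurations.
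\end{proof}

For $z\in X^N$, let $p(z)$ and $q(z)$ be the proportions of the points $z_i$ that lie on $H$ and on $Z$. For the subgroup $\tau\mapsto g_{e^\tau}$, the moment map of $(X,\Delta^d)$ equals $-8/9$ on $H$ and $10/9$ on $Z$. So $\mm(\widehat{g_tz})$ is nondecreasing in $t>0$, with limits $2(q-\frac49)$ at $0$ and $2(\frac59-p)$ at $\infty$. Consequently
\[
(X^N)_{ss}=\{p\le\tfrac59,\ q\le\tfrac49\},
\]
whatever the value of $d$.

\begin{lem}\label{side}
Let $c>0$ be rational, and let $\Theta$ be an effective $G$-invariant $\Q$-divisor with coefficient $5/9$ along $H$ such that $K_X+\Theta+cL\sim_\Q0$. Assume that $(X^N,\Theta_N+c\cd_k)$ is klt on $(X^N)_{ss}$.
\begin{enumerate}
\item[(a)] If $c\theta_k<4/9$, this pair is klt on $\{q\le4/9\}$.
\item[(b)] If $c\theta_k>4/9$, it is klt on $\{p\le5/9\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $K_{X^N}+\Theta_N+c\cd_k\sim_\Q0$, the pair defines a measure $\nu$ on $X^N$, which is locally finite exactly at the klt points. In the chart $[1:x:w]$ its density is
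\[
|P|^{-2c/k}\prod_i|w_i|^{-10/9}h(x_i).
\]
Here $h$ accounts for the fibers in $\Theta$, and $P$ is the Slater determinant, which is homogeneous of degree $kN\theta_k$ in $(w_1,\dots,w_N)$. Therefore
\[
\nu(g_tA)=|t|^{2N(\frac49-c\theta_k)}\nu(A)
\]
for Borel sets $A$.

The set $\Sigma=\{g_tz\ ;\ \mm(\hat z)=0,\ e^{-1}\le t\le e\}$ is compact and semistable, so $\nu(\Sigma)<\infty$. Up to the null set $\{p+q>0\}$, the open set $\{\mm(\hat z)<0\}$ is covered by the sets $g_{e^{-j}}\Sigma$, $j\ge0$. In case (a) their measures form a convergent geometric series. So the pair is klt on $\{\mm(\hat z)<0\}$, and by invariance on $\{q<4/9\}$. Points with $q=4/9$ are semistable. This proves (a). For (b), cover $\{\mm(\hat z)>0\}$ by the sets $g_{e^j}\Sigma$ instead.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example} from Theorem \ref{main}]
By Lemma \ref{limit} and Corollary \ref{poly}, there is a rational $c\in(1,11/9)$ such that $(X^N,\Delta^3_N+c\cd_k)$ is klt on $(X^N)_{ss}$ for large $k$. Using the three fibers of $\Delta^3$, put
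\[
\Theta=\tfrac59H+(\tfrac{13}9-c)Z+\tfrac13(\tfrac{22}9-2c)(F_1+F_2+F_3).
\]
Then $\frac59H\le\Theta\le\Delta^3$ and $K_X+\Theta+cL\sim_\Q0$. Fix any $d\ge3$ with $\frac4{9d}\le\frac{c-1}{2c}$. We claim that for large $k$ the pair $(X^N,\Delta_N+\cd_k)$ is klt at every point $z$.

Suppose first that $p(z)\le5/9$. For large $k$ we have $c\theta_k>4/9$. By Lemma \ref{side}(b), the divisor $\frac59H_N+c\cd_k$ is klt at $z$. The divisor $(\frac59H+\frac12\Gamma_d)_N$ has simple normal crossings and is also klt. The convex combination of these two divisors with weights $1/c$ and $1-1/c$ is klt at $z$, and it dominates $\Delta_N+\cd_k$.

Suppose now that $p(z)\ge5/9$. The point $z_\infty=\lim_{t\to\infty}g_tz$ has $q(z_\infty)=1-p(z)\le4/9$. By Lemma \ref{limit}, Corollary \ref{poly} and the inequality $\theta_k<4/9$, Lemma \ref{side}(a) applies to $\Delta^d_N+\cd_k$ for large $k$. So this divisor is klt at $z_\infty$.

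The divisors $(g_{1/s}\Delta)_N+\cd_k$ are the fibers of an effective $\Q$-divisor on $X^N\times\C_s$, whose fiber at $s=0$ is $\Delta^d_N+\cd_k$. By the Ohsawa--Takegoshi theorem, applied to the constant function $1$, this divisor is klt near $(z_\infty,0)$. Hence it is klt at $(g_{1/s}z,s)$ for small $s\neq0$. Over $\C^*$ the family is a product, so $\Delta_N+\cd_k$ is klt at $z$.

The claim is proved, and so $\gamma_k>1$ for all large $k$. On the other hand, the pairs $(X,g_{1/s}\Delta)$ form a special test configuration with central fiber $(X,\Delta^d)$. It is not a product, and its Futaki invariant vanishes by Lemma \ref{limit}. Thus $(X,\Delta)$ is not K-polystable, and by \cite{b4} it has no K\"ahler--Einstein metric.
\end{proof}

\section{An $L^2$ criterion for integrability}

\subsection{The statement}

Let $\Omega\subset\C^r$ be a bounded pseudoconvex domain and $\kappa$ a plurisubharmonic function on $\Omega$. Let $\sigma$ be $e^{-\kappa}$ times Lebesgue measure, and assume $\sigma(\Omega)<\infty$. Let $v=a\log|T|^2-b$, where $T\not\equiv0$ is holomorphic, $a>0$ and $b\in\R$.

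\begin{thm}\label{l2}
Let $\Omega'\subset\Omega$ be open, and assume the following.
\begin{enumerate}
\item[(i)] $v\le0$ on $\Omega$.
\item[(ii)] $\sup_{\Omega'}|F|^2\le D\int_\Omega|F|^2d\sigma$ for all holomorphic functions $F$ on $\Omega$.
\item[(iii)] For some $\tau\ge1$, one has $4000\,D\,\tau e^\tau\sigma\{v<-\tau\}\le1$.
\end{enumerate}
Then $\int_{\Omega'}e^{-v}d\sigma<\infty$.
\end{thm}

We use H\"ormander's theorem in the following form; see \cite{bl}. Let $\Phi$ be plurisubharmonic on $\Omega$, and let $\alpha$ be a smooth $\dbar$-closed $(0,1)$-form with $\ii\,\bar\alpha\wedge\alpha\le h\,\ii\di\dbar\Phi$ for a bounded function $h\ge0$. Then $\dbar u=\alpha$ has a solution with $\int|u|^2e^{-\Phi}\le\int he^{-\Phi}$.

\subsection{The weight, the cutoff and the correction}

Put
\[
\Phi=\kappa+v+\rho(v),\qquad \rho(s)=\frac1\tau\log(1+e^{s+\tau}).
\]
Up to a constant, $\rho(v)$ is the auxiliary function $\frac1\mu\log(e^v+\ve^2)$ of \cite{v}, with $\mu=\tau$ and $\ve^2=e^{-\tau}$. With this choice it is bounded, so we may place it in the weight and dispense with the twist. Indeed $\rho$ is convex and increasing, $0\le\rho\le2$ on $(-\infty,0]$, and $\rho''\ge1/(6\tau)$ on $[-\tau-1,-\tau]$.

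\begin{proof}[Proof of Theorem \ref{l2}]
Choose a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,-1]$, $\chi=0$ on $[0,\infty)$ and $|\chi'|\le2$. The form $\alpha=\dbar(\chi(v+\tau))$ is smooth. It satisfies the hypothesis of H\"ormander's theorem with $h=24\tau$ on $\{-\tau-1<v<-\tau\}$ and $h=0$ elsewhere. So there is $u$ with $\dbar u=\alpha$ and
\[
\int_\Omega|u|^2e^{-v}d\sigma\le24e^3\,\tau e^\tau\sigma\{v<-\tau\}.
\]
The function $F=\chi(v+\tau)-u$ is holomorphic, and by (i)
\[
\int_\Omega|F|^2d\sigma\le1000\,\tau e^\tau\sigma\{v<-\tau\}.
\]
By (ii) and (iii), $|F|\le1/2$ on $\Omega'$. Hence $|u|\ge1/2$ on $\Omega'\cap\{v<-\tau-1\}$, and $e^{-v}$ is integrable on this set. On the rest of $\Omega'$ it is bounded.
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on the basis $s_1,\dots,s_N$ is orthonormal in $L^2(\lambda)$, and
\[
f(x)=\frac1k\log|\det(s_i(x_j))|^2 .
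\]
The pair $(X^N,\Delta_N+\gamma\cd_k)$ is klt at a point exactly when $e^{-\gamma f}$ is $dV^N$-integrable near it. For $\vp\in\ch$ put
\[
\|s\|_\vp^2=\int|s|^2e^{-k\vp}d\lambda,\qquad \cl_k(\vp)=-\frac1{kN}\log\det\big(\langle s_i,s_j\rangle_\vp\big).
\]
If $\sigma_1,\dots,\sigma_N$ is orthonormal for $\|\cdot\|_\vp$, then
\begin{equation}\label{gram}
|\det(\sigma_i(x_j))|^2=e^{k(f+N\cl_k(\vp))},\qquad
\int_{X^N}e^{k(f+N\cl_k(\vp)-\sum\vp(x_i))}d\lambda^N=N!.
\end{equation}

\subsection{Known results}

Let $\PSH_0$ be the set of $\omega$-plurisubharmonic functions with supremum $0$. It is compact in $L^1(\lambda)$. We shall use the following facts.
\begin{enumerate}
\item[(A)] There are $\alpha,C_0>0$ with $\int e^{-\alpha\psi}d\lambda\le C_0$ for all $\psi\in\PSH_0$. For continuous $u$, the set $\{\psi\in\PSH_0\,;\,\psi<u\}$ is open \cite{gz}.
\item[(B)] The function $c(\psi)=\sup\{c\,;\,e^{-c\psi}\in L^1(\lambda)\}$ is lower semicontinuous on $\PSH_0$. The map $\psi\mapsto e^{-c\psi}\in L^1(\lambda)$ is continuous on $\{c(\psi)>c\}$ \cite{dk}.
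\item[(C)] If $c(\psi)<\infty$, then $\psi$ has a positive Lelong number and therefore infinite energy. That is, $\inf\{\ce(u)\,;\,u\in\ch,\ u>\psi\}=-\infty$ \cite{gz}.
\item[(D)] For $\vp\in\ch$, the function $N^{-1}\sum|\sigma_j|^2e^{-k\vp}$ converges uniformly to $(\omega+dd^c\vp)^n/\omega^n$, and $\cl_k(\vp)\to\ce(\vp)$ \cite{t,bb}. In particular $f\le o(N)$ uniformly, by Hadamard's inequality.
\item[(E)] The energy $E$ is lower semicontinuous on $\cp$, and continuous on each set $\{\Ent(\cdot|\lambda)\le C\}$ \cite[Theorem 2.17]{bbegz}.
\item[(Z)] Given $\ve\in(0,1)$, for all large $k$ and all $\vp\in\ch$ with $\sup\vp=0$ one has $\cl_k((1-\ve)\vp)\ge\ce(\vp)$ \cite[Section 4]{z}.
\end{enumerate}

We also use Gibbs' inequality $\int h\,d\nu\le\Ent(\nu|\nu_0)+\log\int e^hd\nu_0$. Since the pair is klt, $dV=e^h\lambda$ with $e^h\in L^p(\lambda)$ for some $p>1$. H\"older's inequality, and Gibbs' inequality for $(p-1)\sum h(x_i)$, give a constant $C_1$ independent of $N$ such that
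\begin{equation}\label{compare}
dV^N(A)\le C_1^N\lambda^N(A)^{1-1/p},\qquad
\Ent(\nu|\lambda^N)\le C_1\big(\Ent(\nu|dV^N)+N\big).
\end{equation}

Finally, a measure $\mu$ of finite entropy is a weak limit of volume forms $\mu_j$ with $\limsup\Ent(\mu_j)\le\Ent(\mu)$. To see this, truncate the density, approximate it boundedly by smooth functions supported off $\Delta$, and mix with a small multiple of $\lambda$. The same holds for $\Ent(\cdot|\lambda)$.

\subsection{A tower of Bergman kernels}

For almost every $x'\in X^{N-1}$ the function
\[
\psi_{x'}=f(x',\cdot)-\sup_Xf(x',\cdot)
\]
is defined and lies in $\PSH_0$. It equals $\frac1k\log|s|^2$ for a section $s$ vanishing at the points of $x'$. We show that it is very unlikely to be close to a function with a pole.

\begin{lem}\label{tower}
For any $c,M>0$ there is a compact set $\ck\subset\{\psi\in\PSH_0\,;\,c(\psi)>c\}$ such that
\[
\lambda^{N-1}\{\psi_{x'}\notin\ck\}\le e^{-MN}\qquad\text{for all large }k.
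\]
\end{lem}

\begin{proof}
Fix $u\in\ch$. For $x\in X^N$ and $0\le i\le N-1$, let
\[
\beta_i(y)=\frac1k\log\sup\{|s(y)|^2\ ;\ \|s\|_u\le1,\ s(x_1)=\dots=s(x_i)=0\}.
\]
This is an $\omega$-plurisubharmonic function of $y$ that depends only on $x_1,\dots,x_i$. Put
\[
\Lambda(x)=\sum_{i=1}^N\big(\beta_{i-1}(x_i)-\sup_X\beta_{i-1}\big).
\]
Integrate in $x_N$, then in $x_{N-1}$, and so on. By (A),
\[
\int e^{-\alpha\Lambda}d\lambda^N\le C_0^N .
\]

The number $e^{k\beta_{i-1}(x_i)}$ is the squared distance from the evaluation functional at $x_i$ to the span of the preceding ones. The product of these numbers is the Gram determinant of the functionals. So by \eqref{gram} and (D), for large $k$,
\[
\sum_i\beta_{i-1}(x_i)=f(x)+N\cl_k(u)\le N(\ce(u)+1).
\]

Suppose that $\psi_{x'}<u$, where $x'=(x_1,\dots,x_{N-1})$. The corresponding section has $\|s\|_u\le1$ and $\sup|s|=1$, and it is a competitor in the definition of every $\beta_i$. So $\sup\beta_i\ge0$ for all $i$, and $\Lambda(x)\le N(\ce(u)+1)$ for every $x_N$. Markov's inequality gives
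\begin{equation}\label{below}
\lambda^{N-1}\{\psi_{x'}<u\}\le\big(C_0e^{\alpha(\ce(u)+1)}\big)^N .
\end{equation}

By (B) the set $\{c(\psi)\le c\}$ is compact. By (A) and (C), it is covered by finitely many open sets $\{\psi<u\}$ for which the right side of \eqref{below} is at most $e^{-(M+1)N}$. Let $\ck$ be the complement of their union.
\end{proof}

\subsection{Exchanging the points one at a time}

\begin{defn}
Let $\nu_k$ be symmetric probability measures on $X^N$, indexed by a sequence of levels tending to infinity. We call the sequence \emph{$M$-tame with limit $\mu$} if $\nu_k\le e^{MN}\lambda^N$ for large $k$, and $\hat x\to\mu$ in $\nu_k$-probability.
\end{defn}

\begin{lem}\label{exchange}
Given $M\ge1$ and $\ve>0$, there are continuous functions $w_1,\dots,w_R$ on $X$ with the following property. If $\nu_k$ and $\nu'_k$ are $M$-tame with limits $\mu$ and $\mu'$, then
\[
\limsup_k\frac1N\Big|\int f\,d\nu_k-\int f\,d\nu'_k\Big|\le\ve+\max_r\Big|\int w_r\,d(\mu-\mu')\Big| .
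\]
\end{lem}

\begin{proof}
Choose $c$ with $2(2M+\log2)/c\le\ve$, and take $\ck$ from Lemma \ref{tower} for $c$ and $3M$. For each $\psi\in\ck$, approximation from above gives a continuous $w$ with $\int e^{c|\psi-w|}d\lambda<2$. By (B), this inequality persists for nearby elements of $\ck$. So there are $w_1,\dots,w_R$ and a Borel map $r:\ck\to\{1,\dots,R\}$ with
\begin{equation}\label{net}
\int e^{c|\psi-w_{r(\psi)}|}d\lambda\le2\qquad(\psi\in\ck).
\end{equation}

Let $x$ and $y$ be independent, with laws $\nu_k$ and $\nu'_k$. Their joint law is at most $e^{2MN}\lambda^{2N}$. Let $\psi_i$ be the function $\psi_{x'}$ for $x'=(x_1,\dots,x_{i-1},y_{i+1},\dots,y_N)$. Since $f$ is symmetric, we have the telescoping sum
\[
f(x)-f(y)=\sum_{i=1}^N\big(\psi_i(x_i)-\psi_i(y_i)\big).
\]
Write $\psi_i=U_i+V_i+W_i$ as follows. If $\psi_i\notin\ck$, take $U_i=\psi_i$ and $V_i=W_i=0$. If $\psi_i\in\ck$, take $U_i=0$ and $W_i=w_{r(\psi_i)}$.

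\smallskip\noindent\emph{The terms $U_i$.}
The function $\psi_i$ does not depend on $x_i$ or $y_i$, and $\PSH_0$ is bounded in $L^1(\lambda)$. So Lemma \ref{tower} gives
\[
\EE|U_i(x_i)|+\EE|U_i(y_i)|\le Ce^{2MN}e^{-3MN}.
\]

\smallskip\noindent\emph{The terms $V_i$.}
For fixed $y$, the function $V_i$ depends only on $x_1,\dots,x_{i-1}$. Integrating in the order $x_N,\dots,x_1$ and using \eqref{net}, we get $\int\exp(c\sum|V_i(x_i)|)\,d\lambda^{2N}\le2^N$. By Jensen's inequality,
\[
c\,\EE\sum_i|V_i(x_i)|\le(2M+\log2)N .
\]
The same bound holds for $\sum|V_i(y_i)|$, on integrating in the order $y_1,\dots,y_N$. Together these terms contribute at most $\ve N$.

\smallskip\noindent\emph{The terms $W_i$.}
Let $\ell=\lfloor\sqrt N\rfloor$, and let $A_r$ be the mean of $w_r$ over the last $\ell$ points of $x$. Given $\hat x$, these points are a sample without replacement. Hence $\EE|A_r-\int w_r\,d\hat x|^2\le\sup|w_r|^2/\ell$, and so $\EE|A_r-\int w_r\,d\mu|\to0$.

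Let $i\le N-\ell$. By symmetry and independence, $w_r(x_i)$ and $A_r$ have the same conditional expectation given $x_1,\dots,x_{i-1}$ and $y$. These variables determine $W_i$. Therefore
\[
\Big|\EE\Big(W_i(x_i)-\int W_i\,d\mu\Big)\Big|\le\sum_r\EE\Big|A_r-\int w_r\,d\mu\Big|=o(1),
\]
uniformly in $i\le N-\ell$. Using the first $\ell$ points of $y$, we find in the same way that $\EE(W_i(y_i)-\int W_i\,d\mu')=o(1)$ uniformly in $i>\ell$. The $W_i$ are uniformly bounded, so the excluded indices contribute $O(\sqrt N)$. Finally, $|\int W_i\,d(\mu-\mu')|\le\max_r|\int w_r\,d(\mu-\mu')|$. Adding the three contributions proves the lemma.
\end{proof}

We compare an arbitrary tame sequence with a determinantal point process, for which the mean of $f$ is easy to estimate.

\begin{lem}\label{model}
For every volume form $\mu'$ there is an $(\Ent(\mu'|\lambda)+4)$-tame sequence $\nu'_k$ with limit $\mu'$, defined for all large levels, such that
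\[
\liminf\frac1N\int f\,d\nu'_k\ge-E(\mu').
\]
\end{lem}

\begin{proof}
Write $\mu'=\rho\lambda=(\omega+dd^c\vp)^n/L^n$. By \eqref{gram},
\[
\pi_k=\frac1{N!}\,e^{k(f+N\cl_k(\vp)-\sum\vp(x_i))}\lambda^N
\]
is a probability measure, namely the determinantal process of an orthogonal projection of rank $N$. Under $\pi_k$ the mean of $\hat x$ is $N^{-1}\sum|\sigma_j|^2e^{-k\vp}\lambda$, and the variance of $\int w\,d\hat x$ is at most $\sup|w|^2/N$. By (D), $\hat x\to\mu'$ in probability. Hadamard's inequality, (D) and $N^N\le e^NN!$ give $\pi_k\le e^{2N}\prod\rho(x_i)\,\lambda^N$ for large $k$.

Let $\nu'_k$ be $\pi_k$ conditioned on the event $\int\log\rho\,d\hat x\le\Ent(\mu'|\lambda)+1$. The probability of this event tends to $1$. So $\nu'_k$ is tame as stated, and $\nu'_k\le2\pi_k$. Therefore
\[
0\le\Ent(\nu'_k|\lambda^N)\le\log2+k\int\Big(f+N\cl_k(\vp)-\sum\vp(x_i)\Big)d\nu'_k .
\]
Divide by $kN$, and use (D) and $E(\mu')=\ce(\vp)-\int\vp\,d\mu'$.
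\end{proof}

\begin{prop}\label{super}
Let $\Ent(\mu)<\infty$ and $M>0$. Then $\mu$ has a neighborhood $U\subset\cp$ such that
\[
dV^N\{\hat x\in U,\ f\le-N(E(\mu)+1)\}\le e^{-MN}\qquad\text{for all large }k.
\]
\end{prop}

\begin{proof}
By \eqref{compare}, $\Ent(\mu|\lambda)$ is finite, and it suffices to prove the statement for $\lambda^N$ and all $M$. We may assume $M\ge\Ent(\mu|\lambda)+5$.

Suppose the statement fails. Then there are neighborhoods $U$ shrinking to $\mu$, and levels tending to infinity, for which the set in question has $\lambda^N$-measure greater than $e^{-MN}$. The normalized restrictions $\nu_k$ of $\lambda^N$ to these sets are $M$-tame with limit $\mu$, and $\int f\,d\nu_k\le-N(E(\mu)+1)$.

Take $w_1,\dots,w_R$ from Lemma \ref{exchange} for $M$ and $\ve=1/4$. By approximation and (E), there is a volume form $\mu'$ with
\[
\Ent(\mu'|\lambda)\le\Ent(\mu|\lambda)+1,\quad E(\mu')\le E(\mu)+\tfrac14,\quad\max_r\Big|\int w_r\,d(\mu-\mu')\Big|\le\tfrac14 .
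\]
Lemmas \ref{exchange} and \ref{model} give $\liminf N^{-1}\int f\,d\nu_k\ge-E(\mu)-\frac34$, a contradiction.
\end{proof}

\subsection{From coercivity to integrability}

Proposition \ref{super} controls $f$ only at depth $O(N)$. Theorem \ref{l2} turns this into information about the poles of $f$. It does so locally in $\cp$, which is what the group action requires.

\begin{prop}\label{local}
Let $U\subset\cp$ be open, $\cc\subset U$ compact, and $0<\gamma<\gamma'$. Assume that $\Ent-\gamma'E$ is bounded below on the volume forms in $U$. Then for all large $k$, the pair $(X^N,\Delta_N+\gamma\cd_k)$ is klt at every $z$ with $\hat z\in\cc$.
\end{prop}

\begin{proof}
By approximation and (E), $\Ent\ge\gamma'E-C_2$ on all of $U$. Give $\cp$ the Wasserstein distance, and choose $r>0$ so that the closed $r$-neighborhood $\cc'$ of $\cc$ lies in $U$. We claim that there is $C_3$ such that, for each fixed $t\ge1$,
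\begin{equation}\label{tail}
dV^N\{\hat x\in\cc',\ f\le-tN\}\le e^{-N(\gamma't-C_3)}\qquad\text{for all large }k.
\end{equation}

Let $\mu\in\cc'$. If $\Ent(\mu)<\infty$ and $E(\mu)\le t-1$, apply Proposition \ref{super} with $M=\gamma't$. Otherwise $\Ent(\mu)\ge\gamma'(t-1)-C_2$. In that case Sanov's theorem gives a neighborhood of $\mu$ which contains $\hat x$ with probability at most $e^{-N(\gamma'(t-1)-C_2-1)}$ for large $N$. Finitely many of the neighborhoods so obtained cover $\cc'$, and \eqref{tail} follows.

Cover $X$ by finitely many balls $B'_a$, each relatively compact in a coordinate ball $B_a$ of diameter at most $r$. We take the coordinates, a trivialization of $L$ and a potential $\kappa_a$ of $\Delta$ to be defined near $\overline B_a$. Given $z$ with $\hat z\in\cc$, choose $a_i$ with $z_i\in B'_{a_i}$ and put
\[
\Omega'=\prod B'_{a_i},\qquad\Omega=\prod B_{a_i},\qquad\kappa(x)=\sum\kappa_{a_i}(x_i).
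\]
Then $\hat x\in\cc'$ for all $x\in\Omega$.

Let $T$ be the Slater determinant in these trivializations. There is a constant $C_4>0$, independent of $k$, $t$ and $z$, with the following three properties. First, the measure $\sigma$ of Theorem \ref{l2} satisfies $e^{-C_4N}dV^N\le\sigma\le e^{C_4N}dV^N$. Second, condition (ii) holds with $D=e^{C_4N}$, by the sub-mean value inequality in each factor. Third, $\frac1k\log|T|^2-f=O(N)$ and $f\le o(N)$, so for a suitable $b$ the function $v=\frac\gamma k\log|T|^2-b$ satisfies
\[
\gamma f-C_4N\le v\le\min(\gamma f,0).
\]

Put $\tau=(\gamma t+C_4)N$. Then $\{v<-\tau\}\subset\{f<-tN\}$, and \eqref{tail} gives
\[
D\tau e^\tau\sigma\{v<-\tau\}\le\tau\exp\big(N(C_3+3C_4-(\gamma'-\gamma)t)\big).
\]
Fix $t$ so large that the exponent is negative. The right side then tends to $0$ as $k\to\infty$, independently of $z$. By Theorem \ref{l2}, $e^{-\gamma f}$ is $dV^N$-integrable on $\Omega'$.
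\end{proof}

\subsection{The lower bound}

We now use (F), which says that $\ce(u_g)=0$. Thus $\int u_g\,d\lambda=J(u_g)$, and this is positive unless $g$ preserves $\omega$, that is, unless $g\in K$. Put
\[
b_0=\min_{|\xi|=1}\int u_{\exp\xi}\,d\lambda>0 .
\]
By convexity, $J(u_{\exp\xi})\ge b_0|\xi|$ for $|\xi|\ge1$. Part (a) of the next lemma is also observed in \cite{abs}.

\begin{lem}\label{moment}
There is $b_1>0$ such that the following hold for every volume form $\mu$.
\begin{enumerate}
\item[(a)] There is $g\in G$ with $E(g_*\mu)=E^G(\mu)$ and $\mm(g_*\mu)=0$.
\item[(b)] If $|\mm(\mu)|\le\eta<b_1$, then $E^G(\mu)\ge\frac{b_1-\eta}{b_1+\eta}E(\mu)-\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g=\exp\xi$. Ding's inequality $J(u/2)\le2^{-1-1/n}J(u)$ \cite{di} gives $2\ce(u_g/2)\ge(1-2^{-1/n})J(u_g)$. Use $u_g/2$ in the definition of $E(\mu)$. With $b_1=(1-2^{-1/n})b_0$, we obtain from \eqref{action}
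\begin{equation}\label{proper}
E(\mu)+E(g_*\mu)=2E(\mu)+\int u_g\,d\mu\ge2\ce(u_g/2)\ge b_1(|\xi|-1).
\end{equation}
So $E$ attains a minimum on the orbit of $\mu$. By \eqref{action}, its derivative along the orbit is the moment. This proves (a).

In case (b), convexity gives $E(g_*\mu)\ge E(\mu)-\eta|\xi|$. Bounding $|\xi|$ by \eqref{proper} yields the assertion.
\end{proof}

Let $0<\gamma<\gamma'<\gamma''<\delta^G$. On volume forms we have
\[
\Ent\ge E+(\gamma''-1)E^G-C .
\]
By Lemma \ref{moment}(b) and the inequality $E^G\le E$, there is $\eta>0$ such that $\Ent-\gamma'E$ is bounded below on the volume forms in $U=\{|\mm(\mu)|<\eta\}$. Apply Proposition \ref{local} with $\cc=\{\mm(\mu)=0\}$. For large $k$, the pair $(X^N,\Delta_N+\gamma\cd_k)$ is klt wherever $\mm(\hat z)=0$.

The non-klt locus is closed and $G$-invariant. By characterization (iii) in Section \ref{notation}, it contains no semistable point. Hence
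\[
\liminf\gamma^G_k\ge\delta^G .
\]

\subsection{The upper bound and the end of the proof}

Fix $0<\gamma<\limsup\gamma^G_k$ and $0<\ve<1/(3n+3)$. Let $k$ be a large level with $\gamma<\gamma^G_k$. Write $N=N'+N''$ with $N''=\lceil\ve N\rceil$. Let $W\subset X^{N''}$ be the compact set of those $y$ for which
\[
\int u_{\exp\xi}\,d\hat y\ge b_0/2\qquad\text{whenever }|\xi|=1 .
\]
It contains all $y$ with $\hat y$ close to $\lambda$, so it has interior points when $k$ is large. Put
\[
Q=\Big\{(x,y)\in X^{N'}\times W\ ;\ \Big|\sum_i\mm(x_i)\Big|\le\tfrac12b_0\ve N\Big\}.
\]
For $(x,y)\in Q$ and $|\xi|\ge1$, convexity gives
\[
\sum_iu_{\exp\xi}(x_i)+\sum_ju_{\exp\xi}(y_j)\ge-\tfrac12b_0\ve N|\xi|+\tfrac12b_0N''|\xi|\ge0 .
\]
By characterization (ii) in Section \ref{notation}, the compact set $Q$ lies in $(X^N)_{ss}$. Therefore $\int_Qe^{-\gamma f}dV^N<\infty$.

Let $\mu$ be a volume form with $\mm(\mu)=0$. Below, $C_k$ denotes constants that may depend on $k$ but not on $\mu$. Partition $X$, independently of $k$ and $\mu$, into Borel sets $X_1,\dots,X_R$ on which $\mm$ oscillates by at most $b_0\ve/4$. For each $r$ take $\lfloor N'\mu(X_r)\rfloor$ copies of the normalized restriction of $\mu$ to $X_r$. What remains of $N'\mu$ has integer mass at most $R$, and we divide it into equal probability measures. In this way
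\[
N'\mu=\mu_1+\dots+\mu_{N'},
\]
where all but at most $R$ of the probability measures $\mu_i$ are carried by a single $X_r$.

Let $\nu$ be the product of the $\mu_i$ and of the normalized restriction of $dV^{N''}$ to $W$. Since $\sum\mm(\mu_i)=0$, we have $\nu$-almost surely
\[
\Big|\sum_i\mm(x_i)\Big|\le\tfrac14b_0\ve N+2R\sup|\mm| .
\]
So $\nu$ is carried by $Q$ once $k$ is large, independently of $\mu$. From $\mu_i\le N'\mu$ we get
\begin{equation}\label{ent}
\Ent(\nu|dV^N)\le N\Ent(\mu)+C_k ,
\end{equation}
and Gibbs' inequality on $Q$ gives
\begin{equation}\label{up}
-\gamma\int f\,d\nu\le\Ent(\nu|dV^N)+C_k .
\end{equation}

Let $\vp\in\ch$ be the potential of $\mu$ with $\sup\vp=0$. Apply Gibbs' inequality to the second identity in \eqref{gram}, for the weight $(1-\ve)\vp$. Using (Z), \eqref{compare} and $\vp\le0$, we find
\[
-\int f\,d\nu\ge N\ce(\vp)-(1-\ve)N'\int\vp\,d\mu-\frac{C_1}k\Ent(\nu|dV^N)-C_k .
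\]
For large $k$ we have $(1-\ve)N'\ge(1-3\ve)N$. Aubin's inequality $I\le(n+1)(I-J)$ gives $-\int\vp\,d\mu\le(n+1)E(\mu)+C$. Hence
\begin{equation}\label{down}
-\int f\,d\nu\ge N\big(1-3(n+1)\ve\big)E(\mu)-\frac{C_1}k\Ent(\nu|dV^N)-C_k .
\end{equation}

Combining \eqref{ent}, \eqref{up} and \eqref{down}, we obtain
\[
\Ent(\mu)\ge\tilde\gamma E(\mu)-C_k,\qquad\tilde\gamma=\frac{\gamma(1-3(n+1)\ve)}{1+C_1\gamma/k},
\]
for every volume form with $\mm(\mu)=0$. Since $\cm$ is $G$-invariant, Lemma \ref{moment}(a) shows that $\cm\ge(\tilde\gamma-1)E^G-C_k$ on all volume forms. Thus $\delta^G\ge\tilde\gamma$.

Let $k\to\infty$ through levels with $\gamma<\gamma^G_k$, and then let $\ve\to0$. We conclude that $\delta^G\ge\limsup\gamma^G_k$. Together with the lower bound, this proves Theorem \ref{main}.\qed

\end{document}
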